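\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\D}{\mathbb D}
\newcommand{\Dc}{\overline{\mathbb D}}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\varepsilon}
\newcommand{\PART}{\textnormal{\textsc{Partition}}}
\allowdisplaybreaks[1]

\title[Simultaneous stabilization of scalar plants]{Complexity of simultaneous stabilization\\ of scalar plants}
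\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that it is NP-hard to decide whether three single-input single-output linear plants have a common stabilizing linear controller of unrestricted order, in discrete or in continuous time. In the other direction, we prove that if three or more distinct scalar plants can be stabilized together with margin $\delta$, then they can be stabilized together by a controller whose order and bit size are polynomial in the input size and $1/\delta$. Hence the best common decay rate is computable, and a single algorithm decides simultaneous stabilizability for every family of scalar plants that does not lie exactly at the threshold. We also give stabilizable triples of fixed degree for which every stabilizing controller has order exponential in the input size.
\end{abstract}

\maketitle

\emph{AI Declaration:} This paper, including its proofs, was produced by an AI system. It has not been refereed.

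\section{Introduction}

Let $\D$ be the open unit disk and let $z$ denote the unit delay. A \emph{scalar plant} is a rational function $P=N/D$, where $N,D\in\Q[z]$ are coprime and $D(0)\ne0$. A \emph{controller} is a rational function $Y/X$ with $X,Y\in\R[z]$ and $X(0)\ne0$, and its \emph{order} is $\max\{\deg X,\deg Y\}$. The nonzero poles of the closed loop are the reciprocals of the zeros of
\[
 \chi=DX+NY,
\]
and the controller \emph{stabilizes} the plant if $\chi$ has no zero in $\Dc$. The \emph{simultaneous stabilization} problem asks whether given plants $P_1,\ldots,P_k$ are all stabilized by one controller, of any order. The continuous-time problem reduces to this one by a substitution $z=(\beta-s)/(\beta+s)$ with $\beta>0$. We write $\rho^*$ for the infimum, over all controllers, of the largest modulus of a pole of the $k$ closed loops. The plants are simultaneously stabilizable exactly when $\rho^*<1$.

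One plant can always be stabilized. The case of two plants was solved by Saeks and Murray~\cite{SaeksMurray} and by Vidyasagar and Viswanadham~\cite{VV}, through the parity interlacing test of Youla, Bongiorno, and Lu~\cite{YBL}. The case of three scalar plants has been open since that work of 1982 and is one of the classical problems of linear control; see~\cite{Blondel,BTsurvey,Eremenko}. Conditions on the real axis do not suffice~\cite{BGMR}. Blondel and Gevers~\cite{BlondelGevers} proved that no criterion uses only finitely many arithmetic operations and sign tests on the coefficients, but their theorem says nothing about Turing machines. The order of a stabilizing controller cannot be bounded in terms of the degrees of the plants~\cite{SmithSondergeld,TokerOzbay}, so quantifier elimination gives no decision procedure either. Even for the one-parameter family known as the Belgian chocolate problem, the threshold was determined only recently~\cite{JiWangYu}. To our knowledge, the general three-plant problem has had neither a complexity lower bound nor an algorithm with a guarantee.

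The picture for \emph{static} controllers is now much clearer. Blondel and Tsitsiklis~\cite{BT} proved NP-hardness of simultaneous stabilization by a static gain. Ahmadi, Chaudhry, Narang, and Tang~\cite{ACNT} proved strong NP-hardness of static output feedback stabilization of one plant, by gluing many simultaneous stabilization constraints into a single system. NP-hardness was also obtained in~\cite{Lofberg,BarkaiShames}, and Liu~\cite{Liu} proved completeness for the existential theory of the reals. All these reductions store their variables in the entries of a large gain matrix and depend on the controller having no memory. Neither feature is present in the three-plant problem.

In this paper, we prove that simultaneous stabilization of three scalar plants is NP-hard (Section~\ref{sec:hard}). We then prove an a priori bound on the controller order, for any number $k\ge3$ of scalar plants, in terms of the stability margin (Section~\ref{sec:order}). This bound shows that $\rho^*$ is computable and yields an algorithm that decides the problem whenever $\rho^*\ne1$. The excluded instances are exceptional: replacing $z$ by $tz$ multiplies $\rho^*$ by $t$, so at most one rescaling of a given instance is excluded. In Section~\ref{sec:size}, we show without any complexity-theoretic assumption that no polynomial-time algorithm can list the coefficients of a stabilizing controller. Two questions are not settled here. We do not know whether the equality $\rho^*=1$ can be recognized by an algorithm, and we do not know whether the problem remains NP-hard when the margin is inverse polynomial.

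We use the Turing model. Polynomials are given by dense lists of rational coefficients in binary, and $L$ is the total length of the input. Our reduction starts from \PART\ \cite{GareyJohnson} and proves NP-hardness in the ordinary sense, not the strong sense. The view of simultaneous stabilization as an avoidance and interpolation problem, and the role of the modular function in it, are well known~\cite{Ghosh,Blondel,Eremenko}. Discrete choices of branches in an interpolation problem also arise in the design of stable controllers~\cite{GaneshPearson}. The separation of gadgets along the stability boundary in Section~\ref{sec:hard} is in the spirit of the gluing argument of~\cite{ACNT}.

\section{Hardness for three plants}\label{sec:hard}

This section is devoted to the following theorem.

\begin{theorem}\label{thm:hard}
Deciding whether three scalar plants are simultaneously stabilizable is NP-hard, in both discrete and continuous time.
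\end{theorem}

One of the three plants in the reduction is zero, so the theorem also covers stabilization of two plants by one stable controller. The zero plant is not essential: adding $z$ to every plant and replacing $X$ by $X-zY$ leaves all closed-loop polynomials unchanged.

The reduction has two steps. In Step~1, we encode \PART\ as an interpolation problem for functions with positive real part, in which some nodes offer a choice between two values. Each choice moves an atom of the representing measure slightly to the left or to the right, and a condition at the origin forces these displacements to cancel. In Step~2, we build three plants whose stabilizing controllers solve this interpolation problem. The binary choices come from the two nearest preimages of a point under the modular function.

We first fix notation and state three lemmas. A holomorphic function $f$ is \emph{real} if $f(\bar z)=\overline{f(z)}$. We write
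\[
 \omega(z)=\frac{1+z}{1-z},\qquad K(\zeta,z)=\frac{\zeta+z}{\zeta-z}.
\]

\begin{lemma}[Avoidance]\label{lem:avoid}
Let $U,\Pi\in\Q[z]$ with $\Pi\ne0$ and $\Pi(0)=0$, and suppose that $U\notin\{0,1\}$ at every zero of $\Pi$. The plants
\begin{equation}\label{eq:plants}
 P_1=0,\qquad P_2=\frac{\Pi}{U},\qquad P_3=\frac{\Pi}{U-1}
\end{equation}
are simultaneously stabilizable if and only if there is a real function $f$ that omits the values $0$ and $1$ on $\Dc$ and for which $(f-U)/\Pi$ is holomorphic near $\Dc$.
\end{lemma}

\begin{proof}
Put $f=U+\Pi Y/X$. The three closed-loop polynomials are $X$, $Xf$, and $X(f-1)$, which proves necessity. For sufficiency, take $X=1$ and let $Y$ be a sufficiently long Taylor polynomial of $(f-U)/\Pi$.
\end{proof}

Let $\lambda$ be the elliptic modular function; see, e.g.,~\cite{Ahlfors,Nehari}. It is a covering map from the upper half-plane onto $\C\setminus\{0,1\}$, and $\lambda(i)=1/2$. Its fibers are the orbits of the group $\Gamma(2)$ of maps $\tau\mapsto(a\tau+b)/(c\tau+d)$ with $ad-bc=1$, $a,d$ odd, and $b,c$ even. Moreover, $\lambda(\tau)=\Lambda(e^{i\pi\tau})$, where
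\begin{equation}\label{eq:Lambda}
 \Lambda(q)=16q\prod_{l\ge1}\Bigl(\frac{1+q^{2l}}{1+q^{2l-1}}\Bigr)^8 .
\end{equation}
Define $E(\phi)=\lambda(i\omega(\phi))$. Then $E:\D\to\C\setminus\{0,1\}$ is a real covering map with $E(0)=1/2$.

\begin{lemma}[Fibers of $E$]\label{lem:fibers}
There is an absolute constant $\eta>0$ for which the following statements hold:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,topsep=3pt,itemsep=2pt]
\item If $E(\phi)=1/2$ and $\phi\ne0$, then $|\phi|\ge1/\sqrt2$.
\item If $|\phi|\le1/3$, then every other point in the fiber through $\phi$ has modulus greater than $2/5$.
\item If $|\phi|\le0.95$ and $\Imm\omega(\phi)=1$, then $E(\phi)=E(\bar\phi)\in\R$, and every point of this fiber other than $\phi,\bar\phi$ has modulus at least $|\phi|+\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau=i\omega(\phi)$, and let $\phi'\in\D$ correspond to $(a\tau+b)/(c\tau+d)$. Then
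\begin{equation}\label{eq:cosh}
 2\,\frac{1+|\phi'|^2}{1-|\phi'|^2}=\frac{|a\tau+b|^2+|c\tau+d|^2}{\Imm\tau}.
\end{equation}
For $\tau=i$ and a nontrivial element of $\Gamma(2)$, the right side is $a^2+b^2+c^2+d^2\ge6$. This gives~(i).

The hyperbolic distance from $0$ to $\phi$ is $\log\omega(|\phi|)$, and $\Gamma(2)$ acts by isometries. So~(i) and the triangle inequality give $\omega(|\phi'|)\ge(3+2\sqrt2)/2>\omega(2/5)$ in case~(ii).

In case~(iii), we have $\tau=-1+iy$, with $y$ in a fixed compact subset of $(0,\infty)$. The point $\tau+2$ corresponds to $\bar\phi$, so $E(\phi)=E(\bar\phi)=\overline{E(\phi)}$. The numerator on the right side of~\eqref{eq:cosh} is
\[
 (b-a)^2+(d-c)^2+(a^2+c^2)y^2 ,
\]
where $a$, $b-a$, and $d-c$ are odd and $c$ is even. It equals $2+y^2$ for the maps $\tau\mapsto\tau$ and $\tau\mapsto\tau+2$. For every other element of $\Gamma(2)$, it is larger by at least $\min\{8,4y^2\}$.
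\end{proof}

Since $E$ is a covering map and a local hyperbolic isometry, fibers move uniformly. Precisely, if $|\phi|\le0.95$ and $t=|b-E(\phi)|$ is small, then the fibers over $b$ and over $E(\phi)$ can be matched so that corresponding points are at hyperbolic distance $O(t)$. We use this together with Lemma~\ref{lem:fibers} when we round to rational numbers.

Next, let $z_1,\ldots,z_M$ be distinct nonzero points of $\D$. For \emph{data} $m_0,m_1\in\R$ and $g_1,\ldots,g_M\in\C$, consider the interpolation conditions
\begin{equation}\label{eq:interp}
 g(0)=m_0,\qquad g'(0)=2m_1,\qquad g(z_j)=g_j\quad(1\le j\le M).
\end{equation}
With $h_j=(m_0+\bar g_j)/2$, define a Hermitian form in $u=(u_0,u_1)\in\C^2$ and $v\in\C^M$ by
\begin{equation}\label{eq:Q}
\begin{aligned}
 Q(u,v)={}&m_0\norm{u}^2+2m_1\Ree(u_0\bar u_1)
 +2\Ree\sum_jv_j\bigl(\bar u_0h_j+\bar u_1(m_1+\bar z_jh_j)\bigr)\\
 &+\sum_{j,l}v_j\bar v_l\,\frac{\bar g_j+g_l}{2(1-\bar z_jz_l)} .
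\end{aligned}
\end{equation}
Note that $Q$ depends real-linearly on the data.

\begin{lemma}[Pick criterion]\label{lem:pick}
If $g(z)=\int K(\zeta,z)\,d\mu(\zeta)$ satisfies~\eqref{eq:interp}, where $\mu$ is a positive measure on the unit circle, then
\begin{equation}\label{eq:gram}
 Q(u,v)=\int\Bigl|u_0+u_1\zeta+\sum_j\frac{v_j}{1-\bar z_j\zeta}\Bigr|^2d\mu(\zeta).
\end{equation}
Thus $Q\succeq0$ whenever~\eqref{eq:interp} has a holomorphic solution with $\Ree g>0$ on $\D$. Conversely, if $Q\succ0$, then~\eqref{eq:interp} has a solution that is holomorphic near $\Dc$ and has $\Ree g>0$ on $\Dc$.
\end{lemma}

\begin{proof}
Identity~\eqref{eq:gram} follows by expanding the square, and the second claim follows from the Herglotz representation. The Pick--Carath\'eodory theorem (see, e.g.,~\cite{Sarason}) states that $Q\succeq0$ implies the existence of a solution with $\Ree g\ge0$ on $\D$. If $Q\succ0$, then for $R>1$ close to $1$, the form with nodes $z_j/R$ and with $Rm_1$ in place of $m_1$ is still positive definite. Rescaling a solution of that problem gives the last claim.
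\end{proof}

We are ready for the reduction.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
\PART\ asks whether given positive integers $s_1,\ldots,s_\nu$ admit signs with $\sum\pm s_l=0$. Put $A=1+\sum_ls_l$. Replace each $s_l$ by the two numbers $A+s_l$ and $A$, and append any even number of further copies of $A$. The answer is unchanged. We may therefore assume that the instance consists of $n$ integers in $[A,2A]$, with $n$ larger than any absolute constant that we need. All constants implicit in $O(\cdot)$ and $\asymp$ are absolute.

Let $M=8n$ and $\theta_j=2\pi j/M$ for $j\in\Z/M\Z$. We call the $n$ integers $a_j$, $j\in V=\{n+1,\ldots,2n\}$. Note that $\sin\theta_j\ge1/\sqrt2$ for $j\in V$. Let $\eps=2^{-J}$ be the largest power of two that is at most $1/(AM^7)$, and put $\sigma=3\eps^2/A$. Define small angles $\beta_j\ge0$ by
\[
 \sin\theta_j\sin\beta_j=\eps a_j/A\quad\text{and}\quad\beta_{-j}=\beta_j\quad(j\in V),
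 \qquad\beta_j=0\quad(j\notin V\cup-V).
\]
Then $\eps\le\beta_j\le3\eps$ for $j\in V$.

\smallskip
\noindent\emph{Step 1: An interpolation problem with binary choices.}

For $x\in\{\pm1\}^V$, define points on the unit circle by
\[
 \zeta_j(x)=e^{i(\theta_j-x_j\beta_j)}\quad\text{and}\quad\zeta_{-j}(x)=\overline{\zeta_j(x)}\quad(j\in V),
 \qquad\zeta_j(x)=e^{i\theta_j}\quad(j\notin V\cup-V).
\]
Let $\mu_x$ place mass $3\eps$ at each of them, and set
\[
 m_0^*=3\eps M+\sigma,\qquad m_1^*=3\eps\sum_j\cos\theta_j\cos\beta_j,
 \qquad\Delta(x)=\frac{6\eps^2}{A}\sum_{j\in V}x_ja_j .
\]
The total mass of $\mu_x$ is $m_0^*-\sigma$, and $\int\bar\zeta\,d\mu_x=m_1^*+\Delta(x)$. Either $\Delta(x)=0$ or $|\Delta(x)|\ge2\sigma$.

\smallskip
\noindent\textbf{Claim.} \emph{Let the nodes $z_j$, $j\in\Z/M\Z$, satisfy $1-|z_j|\asymp\eps/M$ and $|z_j-e^{i\theta_j}|=O(\eps/M)$. Suppose that, for some $x$, the data satisfy}
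\begin{equation}\label{eq:data}
 m_0=m_0^*+O(\eps^4),\qquad m_1=m_1^*+O(\eps^4),\qquad g_j=3\eps K(\zeta_j(x),z_j)+O(M^3\eps^2).
\end{equation}
\emph{If $\Delta(x)=0$, then $Q\succ0$. If $\Delta(x)\ne0$, then $Q\not\succeq0$.}
\smallskip

To prove the claim, we compare the data with those of $g^x(z)=\int K(\zeta,z)\,d\mu_x(\zeta)$. Write $\zeta_j=\zeta_j(x)$. We have
\[
 \sum_{l\ne j}K(e^{i\theta_l},e^{i\theta_j})=-i\sum_{l=1}^{M-1}\cot\frac{\pi l}{M}=0 .
\]
Replacing the arguments by $\zeta_l$ and $z_j$ changes each term by $O(\eps M^2)$. Hence $g_j-g^x(z_j)=O(M^3\eps^2)$. Put
\[
 F_j=u_0+u_1\zeta_j+\sum_l\frac{v_l}{1-\bar z_l\zeta_j}.
\]
By~\eqref{eq:gram} and the linearity of $Q$ in the data,
\begin{equation}\label{eq:Qsplit}
 Q(u,v)=3\eps\norm F^2+\sigma\norm u^2-2\Delta(x)\Ree(u_0\bar u_1)+\mathcal E.
\end{equation}
Since $\Delta(x)=O(M\eps^2)$ and $1/|1-\bar z_jz_l|=O(M/\eps)$, formula~\eqref{eq:Q} bounds the remainder by
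\[
 \mathcal E=O(\eps^4)\norm u^2+O(M^3\eps^2)\norm u\sum_j|v_j|+O(M^4\eps)\Bigl(\sum_j|v_j|\Bigr)^2 .
\]
The matrix with entries $\eps/(1-\bar z_l\zeta_j)$ has diagonal entries of modulus at least $1/4$ and off-diagonal entries of size $O(\eps M)$. It is therefore invertible, and its inverse has norm $O(1)$. Consequently $(u,F)$ can be used as coordinates in place of $(u,v)$, and $\sum_j|v_j|=O(\eps M)(\norm u+\norm F)$. It follows that
\[
 \mathcal E=O(M^6\eps^3)\bigl(\norm u^2+\norm F^2\bigr)=O(\sigma/M)\bigl(\norm u^2+\norm F^2\bigr).
\]
If $\Delta(x)=0$, then~\eqref{eq:Qsplit} is positive definite. Otherwise, take $F=0$ and $u=(1,\operatorname{sign}\Delta(x))$. This gives $Q\le-2\sigma+O(\sigma/M)<0$, and the claim is proved.

\smallskip
\noindent\emph{Step 2: Three plants.}

For $0\le l\le J$, let $\alpha_l=(2^l-1)/(2^l+1)$. Define the Blaschke product
\[
 B(z)=\prod_{l=0}^J\frac{z^M-\alpha_l}{1-\alpha_lz^M}=\prod_{l=0}^J\frac{t-2^l}{t+2^l},\qquad t=\omega(z^M).
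\]
Near the origin, $B(z)=B_0z^M+O(z^{2M})$, where $|B_0|=\prod_{l=1}^J\alpha_l\ge1/10$. Also $B(re^{i\theta_j})=B(r)$. Let $\mathcal I$ be the interval of all $r\in(0,1)$ with $2^J\le\omega(r^M)\le32\cdot2^J$. On $\mathcal I$, we have $1-r\asymp\eps/M$ and $0\le B(r)\le31/33$. Moreover, $B=0$ at the left endpoint of $\mathcal I$, and $B\ge1-\sum_l2^{l+1}/(32\cdot2^J)\ge7/8$ at the right endpoint. For $r\in\mathcal I$, put
\[
 \gamma_j(r)=3\eps K(e^{-i\beta_j},r)=3\eps\,\frac{1-r^2+2ir\sin\beta_j}{|e^{-i\beta_j}-r|^2},
 \qquad\phi_j(r)=B(r)\,\omega^{-1}(\gamma_j(r)).
\]

We first choose radii $r_j\in\mathcal I$ with $r_{-j}=r_j$, and we write $\phi_j=\phi_j(r_j)$.

For $j\notin V\cup-V$, let $\omega(r_j^M)=2^{J+1}$. Then $1/10\le B(r_j)\le1/3$, the number $\phi_j$ is real with $|\phi_j|\le1/3$, and $\gamma_j(r_j)\asymp M$.

For $j\in V$, we have $\gamma_j(r)=i\kappa_j+O(1/M)$ on $\mathcal I$, where $\kappa_j=6\eps/\beta_j\in[2,6]$. A direct calculation gives
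\[
 \omega(\phi_j(r))=\frac{\gamma_j(r)+b}{1+b\gamma_j(r)},\qquad b=\frac{1-B(r)}{1+B(r)} .
\]
The imaginary part of this number is $0$ at the left endpoint of $\mathcal I$. At the right endpoint, $b\le1/15$, and the imaginary part is $\kappa_j(1-b^2)/(1+b^2\kappa_j^2)+O(1/M)>3/2$. By the Schwarz--Pick lemma, it is Lipschitz on $\mathcal I$ with constant $O(M/\eps)$. Bisection therefore finds $r_j$ with
\[
 |\Imm\omega(\phi_j)-1|\le\eps^4 .
\]
This forces $B(r_j)\ge|\phi_j|\ge1/4$. Since $|\omega^{-1}(\gamma_j)|=1-O(1/M)$, we also have
\begin{equation}\label{eq:tight}
 B(r_j)=|\phi_j|+O(1/M)\qquad(j\in V).
\end{equation}

We now round. Choose $z_j\in\Q+i\Q$ and $b_j\in\Q$ such that
\[
 z_{-j}=\bar z_j,\qquad b_{-j}=b_j,\qquad z_j=r_je^{i\theta_j}+O(\eps^4),\qquad b_j=E(\phi_j)+O(\eps^4).
\]
A real $b_j$ is available for $j\in V$ by Lemma~\ref{lem:fibers}(iii). Choose also $e_0,e_1\in\Q$ with
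\[
 e_0=E'(0)B_0\,\frac{m_0^*-1}{m_0^*+1}+O(\eps^4),\qquad
 e_1=E'(0)B_0\,\frac{4m_1^*}{(m_0^*+1)^2}+O(\eps^4).
\]
Consider the following conditions on a function $f$:
\begin{equation}\label{eq:fcond}
\begin{gathered}
 f(z)=\tfrac12+e_0z^M+e_1z^{M+1}+O(z^{M+2})\quad(z\to0),\\
 f(z)=\tfrac12\ \text{ whenever }z^M\in\{\alpha_1,\ldots,\alpha_J\},\qquad f(z_j)=b_j\quad(j\in\Z/M\Z).
\end{gathered}
\end{equation}
They say that $(f-U)/\Pi$ is holomorphic, where
\[
 \Pi(z)=z^{M+2}\prod_{l=1}^J(z^M-\alpha_l)\prod_j(z-z_j)
\]
and $U$ is the Hermite interpolant of degree less than $\deg\Pi$. Both polynomials have rational coefficients, and they satisfy the hypotheses of Lemma~\ref{lem:avoid}. The output of the reduction is the triple~\eqref{eq:plants}. We have $J=O(\log A+\log M)$, and $E$ is evaluated only on $|\phi|\le0.95$, where~\eqref{eq:Lambda} converges geometrically. Thus the reduction takes polynomial time.

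To analyze this triple, we attach data to each $x\in\{\pm1\}^V$. Define real numbers $m_0,m_1$, independent of $x$, by
\begin{equation}\label{eq:mdef}
 e_0=E'(0)B_0\,\frac{m_0-1}{m_0+1},\qquad e_1=E'(0)B_0\,\frac{4m_1}{(m_0+1)^2}.
\end{equation}
For $j\in V$, the fiber $E^{-1}(b_j)$ has one point within $O(\eps^4)$ of $\phi_j$ and one within $O(\eps^4)$ of $\bar\phi_j$. Let $\phi_j^x$ be the first if $x_j=1$ and the second if $x_j=-1$, and let $\phi_{-j}^x=\overline{\phi_j^x}$. For the remaining $j$, let $\phi_j^x$ be the real point of $E^{-1}(b_j)$ within $O(\eps^4)$ of $\phi_j$. Put
\[
 g_j=\omega\bigl(\phi_j^x/B(z_j)\bigr).
\]
Without rounding, $g_j$ would equal $3\eps K(\zeta_j(x),r_je^{i\theta_j})$. Rounding changes $B$ by $O(M\eps^3)$ and changes $3\eps K$ by $O(M^2\eps^3)$. Furthermore, $B(r_j)\ge1/10$ and $|\omega'|=O(M^2)$ at the points in question. Hence the data satisfy~\eqref{eq:data}, and the claim applies to them.

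Suppose that $\sum x_ja_j=0$ for some $x$. By the claim and Lemma~\ref{lem:pick}, the corresponding conditions~\eqref{eq:interp} have a solution $g$ with positive real part on $\Dc$. The data are symmetric under conjugation, so averaging $g(z)$ with $\overline{g(\bar z)}$ makes $g$ real. Then $f=E\bigl(B\cdot\omega^{-1}(g)\bigr)$ is real and holomorphic near $\Dc$, omits $0$ and $1$, and satisfies~\eqref{eq:fcond}. By Lemma~\ref{lem:avoid}, the three plants are simultaneously stabilizable.

Conversely, suppose that they are simultaneously stabilizable, and let $f$ be as in Lemma~\ref{lem:avoid}. Write $f=E\circ\Phi$ with $\Phi:\D\to\D$ and $\Phi(0)=0$. The lift $\Phi$ is unique, hence real. We show by induction that $B$ divides $\Phi$. The factor $z^M$ divides $\Phi$ by~\eqref{eq:fcond}. Suppose that the factors with indices $0,\ldots,l$ divide $\Phi$, where $l<J$. At a point with $z^M=\alpha_{l+1}$, the Schwarz lemma gives
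\[
 |\Phi(z)|\le\frac{2^{l+1}-2^l}{2^{l+1}+2^l}=\frac13 .
\]
Since $E(\Phi(z))=1/2$ at this point, Lemma~\ref{lem:fibers}(i) gives $\Phi(z)=0$, which completes the induction.

Thus $\Phi=B\psi$ with $|\psi|\le1$. By~\eqref{eq:fcond} and~\eqref{eq:mdef}, the function $g=\omega(\psi)$ satisfies $g(0)=m_0>0$ and $g'(0)=2m_1$, and it has positive real part. Each $\Phi(z_j)$ lies in $E^{-1}(b_j)$ and has modulus at most $|B(z_j)|$. For $j\notin V\cup-V$, Lemma~\ref{lem:fibers}(ii) leaves only the point near $\phi_j$. For $j\in V$, Lemma~\ref{lem:fibers}(iii) and~\eqref{eq:tight} leave only the points near $\phi_j$ and $\bar\phi_j$. As $\Phi$ is real, there is an $x$ such that $\Phi(z_j)=\phi_j^x$ for all $j$. So $g$ solves~\eqref{eq:interp} for this $x$. Lemma~\ref{lem:pick} gives $Q\succeq0$, and the claim gives $\sum x_ja_j=0$.

This proves the theorem in discrete time. For continuous time, note that $\Pi(-1)\ne0$. After adding $0$, $\Pi$, or $2\Pi$ to $U$, which does not affect~\eqref{eq:fcond}, we may assume that $U(-1)\notin\{0,1\}$. The substitution $z=(1-s)/(1+s)$ then produces three proper plants, and it identifies $\Dc$ with the closed right half-plane together with $\infty$. Because $P_1=0$, a stabilizing controller in either setting has no pole in this region, so it is admissible in the other setting as well.
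\end{proof}

\section{Order bounds and algorithms}\label{sec:order}

We now turn to upper bounds. The next theorem applies to any number $k\ge3$ of scalar plants.

\begin{theorem}\label{thm:order}
There is an absolute constant $c$ with the following property. Let $P_1,\ldots,P_k$ be $k\ge3$ distinct scalar plants of total size $L$, and let $0<\delta\le1$. Suppose that some controller, of any order, makes all $k$ closed-loop polynomials zero-free in $|z|<1+\delta$. Then the plants are simultaneously stabilized by a controller $Y/X$, where $X,Y\in\Z[z]$ have degrees and coefficient bit lengths at most $(L/\delta)^c$.
\end{theorem}

The third plant is what makes such a bound possible. For the two plants $0$ and $z(2^nz-1)/(1+2^nz)$, the proof of Lemma~\ref{lem:avoid} shows that the task is to find a zero-free $f$ with $f(0)=1$ and $f(2^{-n})=2$. The entire function $2^{2^nz}$ shows that every margin can be achieved. However, a rational $f$ of degree $d$ without zeros or poles in $\D$ satisfies $|f'/f|\le4d$ on $|z|\le1/2$, so $d\ge2^{n-2}\log2$.

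In this section, $\poly$ denotes a quantity bounded by a fixed power of $L/\delta$, and $C$ denotes an absolute constant. Both may change from line to line. We write $R_l=1+l\delta/8$. After clearing denominators, $P_i=N_i/D_i$, where $N_i,D_i$ are integer polynomials whose degrees and coefficient bit lengths are $O(L)$.

We use two classical results. The first is Landau's theorem in the form of Hempel~\cite{Hempel}: if $f$ is holomorphic and omits $0$ and $1$ in the disk of radius $d$ about $z$, then
\begin{equation}\label{eq:landau}
 \Bigl|\frac{f'(z)}{f(z)}\Bigr|\le\frac{2\bigl(\bigl|\log|f(z)|\bigr|+5\bigr)}{d}.
\end{equation}
The second is the root separation bound of Mahler~\cite{Mahler}: distinct zeros of a nonzero integer polynomial, whose degree and coefficient bit lengths are $O(L)$, are at distance at least $2^{-L^{O(1)}}$.

Integrating~\eqref{eq:landau} along a path gives bounds on $\log|f|$ that are exponential in $L/\delta$, which is too weak for our purpose. The following lemma gives a polynomial bound. It is a Harnack inequality for a harmonic function that need not have a constant sign.

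\begin{lemma}[Harnack inequality for three units]\label{lem:harnack}
Let $p_1,p_2,p_3$ be nonzero integer polynomials whose degrees and coefficient bit lengths are $O(L)$. Let $\chi_1,\chi_2,\chi_3$ be holomorphic and zero-free in $|z|<1+\delta$, and suppose that
\[
 p_1\chi_1+p_2\chi_2+p_3\chi_3=0 .
\]
Then $h=\log|\chi_1/\chi_2|$ satisfies
\[
 |h(z)|\le\poly\cdot\bigl(1+|h(z')|\bigr)\qquad\text{whenever }|z|,|z'|\le R_5 .
\]
\end{lemma}

\begin{proof}
Let $Z$ be the set of zeros of $p_1p_2p_3$, so that $|Z|=O(L)$. Choose $\varrho\le\delta/32$ with $\log(1/\varrho)\le\poly$ such that distinct points of $Z$ are at least $3\varrho$ apart. Put $d(z)=\min\{\dist(z,Z),\delta/8\}$.

The function $f=-p_1\chi_1/(p_2\chi_2)$ satisfies $1-f=-p_3\chi_3/(p_2\chi_2)$. So it is holomorphic and omits $0$ and $1$ away from $Z$. Suppose that $|z|\le R_7$ and $\dist(z,Z)\ge\varrho$. Then $\varrho^{\deg p_i}\le|p_i(z)|\le2^{O(L)}$, and hence $\bigl|\log|p_1/p_2|\bigr|\le\kappa$ for some $\kappa\le\poly$ independent of $z$. Take $\kappa\ge1+\deg p_1+\deg p_2$. Since $|p_i'/p_i|\le(\deg p_i)/d(z)$, inequality~\eqref{eq:landau} shows that the harmonic function $v=h/\kappa$ satisfies
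\begin{equation}\label{eq:grad}
 |\nabla v(z)|\le C\,\frac{1+|v(z)|}{d(z)}\qquad\bigl(|z|\le R_7,\ \dist(z,Z)\ge\varrho\bigr).
\end{equation}

We next extend this estimate across $Z$. Consider a disk of radius $\varrho$, centered at a point of $Z$, that meets $|z|\le R_6$. On its boundary circle, \eqref{eq:grad} holds with $d(z)=\varrho$. Therefore $\log(1+|v|)$ varies by at most $C$ along this circle. Let $W$ be the maximum of $1+|v|$ on the circle. We claim that $1+|v|\ge W/C$ throughout the disk. If $v$ vanishes somewhere on the circle, this holds because $W\le C$. If not, then $v$ has a constant sign on the circle, and the claim follows from the minimum principle. Since $|\nabla v|$ is subharmonic, it is at most $CW/\varrho$ throughout the disk. We conclude that
\[
 |\nabla v(z)|\le C\,\frac{1+|v(z)|}{\max\{d(z),\varrho\}}\qquad(|z|\le R_6).
\]

Now let $S=\sqrt{1+v^2}$. As $v$ is harmonic, the Laplacian of $S$ is $\nabla^2S=|\nabla v|^2/S^3$. Hence
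\[
 0\le\nabla^2S(\xi)\le\frac C{\delta^2}+\sum_{z_0\in Z}\frac C{\max\{|\xi-z_0|,\varrho\}^2}\qquad(|\xi|\le R_6).
\]
Write $S=H-G$ on $|z|\le R_6$, where $H$ is harmonic with the same boundary values as $S$, and $G$ is the Green potential of $\nabla^2S$. The Green function of this disk is at most $\log(4/|z-\xi|)$. Splitting the integral according to whether $|z-\xi|\ge\varrho$ gives
\[
 \int_{|\xi|\le R_6}\frac{\log(4/|z-\xi|)}{\max\{|\xi-z_0|,\varrho\}^2}\,dA(\xi)\le C\log^2(4/\varrho).
\]
Thus $0\le G\le\poly$. The function $H\ge S$ is positive, so the classical Harnack inequality gives
\[
 S(z)\le H(z)\le\frac C{\delta^2}H(z')\le\frac C{\delta^2}\bigl(S(z')+\poly\bigr)\qquad(|z|,|z'|\le R_5).
\]
Multiplying by $\kappa$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Let $\Delta_{ij}=D_iN_j-D_jN_i$. For $i\ne j$, this is a nonzero integer polynomial. Since $N_i$ and $D_i$ are coprime, there are $F_i,G_i\in\Q[z]$, of size polynomial in $L$, with $D_iF_i+N_iG_i=1$. In particular,
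\begin{equation}\label{eq:bezout}
 2^{-\poly}\le\norm{(D_i(z),N_i(z))}\le2^{\poly}\qquad(|z|\le2).
\end{equation}
It suffices to find $\widehat X,\widehat Y\in\Q[z]$ of size $\poly$ such that
\begin{equation}\label{eq:goal}
 |D_j\widehat X+N_j\widehat Y|\ge2^{-\poly}\quad\text{on }\Dc\qquad(1\le j\le k).
\end{equation}
Indeed, adding a constant of size $2^{-\poly}$ to $\widehat X$ then ensures $\widehat X(0)\ne0$, and we can clear denominators.

First, suppose that there is an index $i$ such that no $\Delta_{ij}$ with $j\ne i$ has a zero in $|z|\le R_1$. Then $|\Delta_{ij}|\ge(\delta/8)^{\deg\Delta_{ij}}$ on $\Dc$. Take
\[
 (\widehat X,\widehat Y)=(N_i,-D_i)+t(F_i,G_i).
\]
The $i$th closed-loop polynomial is $t$, and the $j$th is $-\Delta_{ij}+t(D_jF_i+N_jG_i)$. A suitable $t=2^{-\poly}$ gives~\eqref{eq:goal}.

Second, suppose that there is no such index. Let $Y/X$ be the controller in the hypothesis, and let $\chi_i=D_iX+N_iY$. Fix $i$. There are an index $j\ne i$ and a point $|z_0|\le R_1$ with $\Delta_{ij}(z_0)=0$. The vectors $(D_i,N_i)$ and $(D_j,N_j)$ are proportional at $z_0$, and $\chi_i(z_0)/\chi_j(z_0)$ is the factor of proportionality. By~\eqref{eq:bezout}, the logarithm of its modulus is at most $\poly$ in absolute value. For any third index $l$, we have the identity
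\[
 \Delta_{jl}\chi_i+\Delta_{li}\chi_j+\Delta_{ij}\chi_l=0 .
\]
Lemma~\ref{lem:harnack} therefore gives $|\chi_j/\chi_i|\le2^{\poly}$ on $|z|\le R_5$. By Cramer's rule,
\[
 \Delta_{ij}X=N_j\chi_i-N_i\chi_j,\qquad\Delta_{ij}Y=D_i\chi_j-D_j\chi_i .
\]
Some circle about the origin, with radius between $R_4$ and $R_5$, stays at distance at least $\delta/(CL)$ from every zero of $\Delta_{ij}$. On this circle, $|\Delta_{ij}|\ge2^{-\poly}$. The maximum principle now gives
\begin{equation}\label{eq:bounded}
 |X/\chi_i|+|Y/\chi_i|\le2^{\poly}\qquad(|z|\le R_4).
\end{equation}
This holds for every $i$.

Put $\widetilde X=X/\chi_1$ and $\widetilde Y=Y/\chi_1$. These functions are real and holomorphic in $|z|<1+\delta$, and they are bounded by $2^{\poly}$ on $|z|\le1+\delta/2$. For each $j$, we have
\[
 \frac1{D_j\widetilde X+N_j\widetilde Y}=\frac{\chi_1}{\chi_j}=D_1\frac X{\chi_j}+N_1\frac Y{\chi_j}.
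\]
So~\eqref{eq:bounded} implies that $|D_j\widetilde X+N_j\widetilde Y|\ge2^{-\poly}$ on $\Dc$. By Cauchy's estimates, the $\nu$th Taylor coefficients of $\widetilde X$ and $\widetilde Y$ have modulus at most $2^{\poly}(1+\delta/2)^{-\nu}$. Truncating both series at degree $\poly$ and rounding the coefficients to $\poly$ bits gives polynomials that satisfy~\eqref{eq:goal}.
\end{proof}

Theorem~\ref{thm:order} turns a failed search over controllers of bounded size into a proof that no controller of any order achieves a given decay rate.

\begin{corollary}\label{cor:alg}
For families of $k\ge3$ distinct scalar plants, the following statements hold:
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*,topsep=3pt,itemsep=2pt]
\item Given rational numbers $r>0$ and $\delta\in(0,1]$, there is a test that accepts if $\rho^*<r/(1+\delta)$ and rejects if $\rho^*\ge r$. It runs in nondeterministic time polynomial in the input size and $1/\delta$.
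\item There is an algorithm that computes $\rho^*$ to any prescribed accuracy.
\item There is an algorithm that never gives a wrong answer and that halts on every instance with $\rho^*\ne1$. It returns either a stabilizing controller or the statement that none exists.
\end{enumerate}
\end{corollary}

\begin{proof}
For~(i), replace each $P_i(z)$ by $P_i(z/r)$, which divides $\rho^*$ by $r$. Guess a controller within the size bound of Theorem~\ref{thm:order}, and accept if it stabilizes the new plants. This check takes polynomial time by the Schur--Cohn criterion. Exhaustive search makes the test deterministic.

For~(ii), fix a rational $t>0$ and run the test for $r=t,2t,3t,\ldots$ with $\delta=t/r$. It accepts when $\rho^*<r-t$ and rejects when $\rho^*\ge r$. The zero controller shows that $\rho^*$ is finite, so some $r$ is accepted. The first such $r$ satisfies $r-2t\le\rho^*<r$.

For~(iii), run the test with $r=1$ and with $r=1+\delta$, for $\delta=1,\frac12,\frac14,\ldots$. Acceptance with $r=1$ produces a stabilizing controller. Rejection with $r=1+\delta$ proves that $\rho^*\ge1$. If $\rho^*\ne1$, then one of these two events occurs for small $\delta$.
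\end{proof}

\section{Controllers of exponential order}\label{sec:size}

The dependence on the margin in Theorem~\ref{thm:order} cannot be reduced to a polynomial in $\log(1/\delta)$, even for three plants of degree at most two. As a result, no polynomial-time algorithm can always list the coefficients of a stabilizing controller, whether or not $\mathrm P=\mathrm{NP}$. This parallels the obstruction found in~\cite{ACNT} for static gains, with the order in place of the bit length. Up to scaling, the family below is an example of Patel, whose exact threshold is derived in~\cite{Eremenko}. What we add is the lower bound on the order.

\begin{theorem}\label{thm:size}
For an integer $n\ge3$, let $\eps=2^{-4n}$ and $a=16(1-\eps)$. The plants
\[
 P_1=0,\qquad P_2=\frac za,\qquad P_3=\frac{z^2}{az-1}
\]
have input size $O(n)$ and satisfy $\rho^*\le1-\eps$. Every controller that stabilizes all three has order at least $2^{n-3}-2$.
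\end{theorem}

\begin{proof}
For a controller $Y/X$, put $f=az+z^2Y/X$. The three closed-loop polynomials are $X$, $Xf/z$, and $X(f-1)$.

First, we bound $\rho^*$. The function $f_0(z)=\Lambda((1-\eps)z)$ is holomorphic in $|z|<1/(1-\eps)$, and $f_0'(0)=a$. Both $f_0/z$ and $f_0-1$ are zero-free in this disk. Take $X=1$, and let $Y$ be a long Taylor polynomial of $(f_0-az)/z^2$. The closed-loop polynomials are then zero-free on any prescribed smaller disk, so $\rho^*\le1-\eps$.

Second, let $Y/X$ be any stabilizing controller. Then $f$ is holomorphic in $\D$, omits $1$, and vanishes only at the origin, where $f'(0)=a$. The map $\Lambda:\D\setminus\{0\}\to\C\setminus\{0,1\}$ is the covering associated with a small loop about $0$. Hence $f=\Lambda\circ q$ for a holomorphic map $q:\D\to\D$ with $q(0)=0$ and $q'(0)=1-\eps$; see also~\cite{Nehari}. By the Schwarz lemma, the function $1-q(z)/z$ has nonnegative real part. Its value at the origin is $\eps$, so
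\[
 |q(z)-z|\le\eps\,\frac{1+|z|}{1-|z|}\qquad(z\in\D).
\]
Let $\varrho=2\sqrt\eps$. On the circle $|z|=1-\varrho$, this bound is at most $\varrho/2$. By Rouch\'e's theorem, $q$ takes every value of modulus at most $1-2\varrho$.

For $1\le l\le2^{n-3}$, the point $\tau_l=i/(2li+1)$ lies in the $\Gamma(2)$-orbit of $i$, and $\Imm\tau_l=1/(4l^2+1)$. The numbers $q_l=e^{i\pi\tau_l}$ are therefore distinct and satisfy $\Lambda(q_l)=1/2$. Moreover,
\[
 |q_l|=e^{-\pi/(4l^2+1)}\le1-\frac1{4l^2+1}\le1-2^{2-2n}=1-2\varrho .
\]
Thus the nonconstant rational function $f$ takes the value $1/2$ at no fewer than $2^{n-3}$ points. Its degree exceeds the order of the controller by at most two.
\end{proof}

\end{document}
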